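\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\con}{\mathbin{\lrcorner}}

\title[The birational Shafarevich conjecture]{The birational Shafarevich conjecture for varieties of general type and an integrality theorem for Kodaira--Spencer classes}
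\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we deduce the Shafarevich conjecture for all varieties of general type from Vojta's height inequality, proofs of which have recently been announced. We prove it in birational form. Over a number field, only finitely many birational classes of given dimension and bounded volume admit a smooth proper model at every place outside a given finite set. These models need not be polarized, minimal, or projective. The main step is unconditional. We show that any smooth proper birational model forces iterated Kodaira--Spencer classes to be $p$-adically integral. We then use this to construct an orbifold of general type which controls the points of good reduction in a family.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

By a theorem of Faltings \cite{Fa}, a number field carries only finitely many curves of a given genus $g\geq2$ with good reduction outside a given finite set of places. Nagamachi and Takamatsu \cite{NT} extended this to proper hyperbolic polycurves. In their theorem, good reduction means the existence of an arbitrary smooth proper model. In this paper, we treat all varieties of general type, under a still weaker condition. We say that a variety has \emph{birational good reduction} at a place if, locally at that place, it is birational to the generic fiber of a smooth proper scheme (cf.\ Definition \ref{red}).

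We use one Diophantine input, namely Vojta's inequality for rational points \cite[Conjecture 3.4.3]{Vo1}. Here $N_S$ denotes the counting function outside $S$.
\begin{itemize}
\item[(V)] Let $V$ be a smooth projective variety over a number field $F$, $E$ a simple normal crossing divisor on $V$, $A$ a big divisor, $S$ a finite set of places, and $\varepsilon>0$. Then, for $x\in V(F)$ outside a proper closed subset,
\[h_{K_V+E}(x)\leq N_S(E,x)+\varepsilon h_A(x)+O(1).\]
\end{itemize}
A proof of Vojta's conjecture was announced by Alp\"oge and a collaborator on 7 December 2026 (cf.\ \cite[\S1.4]{Tu}), and it is the subject of the preprint \cite{OAI}. We have not checked these proofs, so we display (V) as a hypothesis wherever it is used. Granting them, all of our results are unconditional.

\begin{thm}[cf.\ Theorem \ref{main}]\label{intromain}
Assume (V). Let $F$ be a number field, $S$ a finite set of places of $F$, $n$ a positive integer, and $v>0$. Consider the smooth projective varieties of general type over $F$, of dimension $n$ and canonical volume at most $v$, which have birational good reduction outside $S$. They form finitely many birational classes over $F$.
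\end{thm}

In particular, there are only finitely many isomorphism classes of such varieties with ample canonical bundle. The next theorem also covers lower Kodaira dimensions.

\begin{thm}[cf.\ Theorems \ref{szpiro} and \ref{family}]\label{introfamily}
Assume (V). Let $X\to T$ be a smooth projective family over a variety over a number field $F$, whose geometric fibers are connected and have good minimal models. Let $S$ be a finite set of places. Then the fibers $X_t$, $t\in T(F)$, which have birational good reduction outside $S$ form finitely many birational classes over $\overline F$.
\end{thm}

Without (V), finiteness is known for special classes only. Recent examples are hypersurfaces in abelian varieties \cite{LS} and certain very irregular varieties \cite{KM}, treated by the method of \cite{LV}. It is also well known that (V), combined with the theorems of Viehweg--Zuo \cite{VZ} and Campana--P\u{a}un \cite{CP}, gives finiteness for varieties having smooth \emph{canonically polarized} models. Indeed, such models are integral points of a hyperbolic moduli stack (cf.\ \cite{JL} for complete intersections).

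That argument does not apply to Theorem \ref{intromain}. A variety with good reduction need not give an integral point of the moduli stack, as a surface whose reduction contains a $(-2)$-curve shows. Moreover, the smooth models vary with the prime and belong to no bounded family, so they cannot be controlled by spreading out from characteristic $0$. For polycurves, this difficulty is resolved in \cite{NT} by an extension theorem, which rests on fundamental groups. The following result replaces it and does not depend on (V).

\begin{thm}[see Theorem \ref{orb} for the precise statement]\label{introorb}
Let $X\to T$ be as in Theorem \ref{introfamily}, with $T$ geometrically integral and with positive variation. After enlarging $F$, there are a dominant rational map $T\dashrightarrow Z$ to a smooth projective variety of positive dimension and a divisor $D\subset Z$ with the following property. For every $M$, some modification of $Z$ carries an orbifold divisor $\sum(1-b_\nu)D'_\nu$ of general type such that
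\[\textstyle\sum_\nu b_\nu\,(y\cdot D'_\nu)_\fp\geq1\]
whenever $y$ is the image of a general $t\in T(F)$, $X_t$ has birational good reduction at $\fp$, and $0<(y\cdot D)_\fp<M$. Here finitely many primes $\fp$, independent of $t$, are excluded.
\end{thm}

Theorem \ref{introorb} is an arithmetic counterpart of the theorem of Popa and Schnell \cite{PS} on bases of smooth families. It uses the symmetric differentials of \cite{VZ}. The new point is a $p$-adic estimate for these differentials (Proposition \ref{sigma}). The estimate holds because a root of a pluricanonical form on a smooth proper model is a K\"ahler differential, in the derived sense, on every regular model on which the root is defined (Theorem \ref{trace}). We prove this with traces of Atiyah classes, in the manner of \cite{AL} and \cite{BF}. The use of Vojta's inequality on Campana's orbifolds follows \cite{AV}.

The paper is arranged as follows. In Section \ref{local}, we prove the integrality theorem over a discrete valuation ring. In Section \ref{orbsec}, we prove Theorem \ref{introorb}. In Section \ref{famsec}, we combine it with (V) to obtain a height--conductor inequality and Theorem \ref{introfamily}. In Section \ref{gensec}, we deduce Theorem \ref{intromain}.

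\section{Differential forms on regular models}\label{local}

In this section, we study what a smooth proper model imposes on other models. Let $W$ be a complete discrete valuation ring whose field of fractions $K$ has characteristic $0$.

\begin{dfn}\label{red}
\begin{enumerate}
\item A geometrically integral $K$-variety has \emph{birational good reduction} if it is birational over $K$ to the generic fiber of a smooth proper $W$-scheme.
\item Let $\fp$ be a finite place of a number field $F$. Write $W_\fp$ for the completion of the maximal unramified extension of the valuation ring at $\fp$. A geometrically integral $F$-variety $X$ has \emph{birational good reduction at $\fp$} if its base change satisfies (1) for $W=W_\fp$.
\item We put $\cond(X)=\sum\log N\fp$, where $\fp$ runs over the places at which (2) fails.
\end{enumerate}
\end{dfn}

For the rest of this section, $\fX$ is a smooth proper $W$-scheme of relative dimension $n$ with geometrically connected generic fiber.

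\begin{lem}\label{pull}
Let $\fY$ be a proper flat $W$-scheme, and fix a birational map $\fX_K\dashrightarrow\fY_K$ and $m\geq1$.
\begin{enumerate}
\item If $\fY$ is regular, then $H^0(\fY,\omega_{\fY/W}^{m})\subset H^0(\fX,\omega_{\fX/W}^{m})$.
\item Give $W$ its standard log structure. If $\fY$ is log smooth over $W$, with trivial log structure on $\fY_K$, then $H^0(\fY,\Omega^n_{\fY/W}(\log)^{\otimes m})\subset H^0(\fX,\omega_{\fX/W}^{m})$.
\end{enumerate}
\end{lem}

\begin{proof}
The birational map defines a morphism $\phi:U\to\fY$ on an open subscheme $U\subset\fX$ whose complement has codimension $\geq2$. It suffices to check regularity on $U$.

In case (1), the cotangent complex of $\phi$ is locally given by a square matrix which is generically invertible. Its determinant gives a map $\phi^*\omega_{\fY/W}\to\omega_{U/W}$ extending the usual one.

In case (2), let $h$ be a local function on $U$ which is invertible on the generic fiber. Locally $h$ is a unit times a power of a uniformizer of $W$, so $d\log h$ is regular. Hence logarithmic forms pull back to regular forms.
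\end{proof}

\begin{dfn}\label{integral}
Let $\fY$ be an integral regular flat quasi-projective $W$-scheme whose generic fiber has dimension $n$. We do not assume that $\fY_K$ is geometrically connected. Let $E$ be the function field of $\fY$, and $\pi:\fY_K\dashrightarrow\fX_K$ a dominant rational map. Write $\Gamma$ for the normalization of the closure of the graph of $\pi$ in $\fX\times_W\fY$. A form $\omega\in\Omega^n_{E/K}$ is \emph{$\fX$-integral} if it is a global section of the pull-back of $\omega_{\fX/W}$ to $\Gamma$.
\end{dfn}

Since $\Gamma$ is normal, $\omega$ is $\fX$-integral as soon as some power $\omega^m$ is a global section of the pull-back of $\omega_{\fX/W}^m$.

Write $\mathbb L$ for the cotangent complex of $\fY/W$. It is perfect, and its tensor powers are taken in the derived sense. We put
\[\Alt(\alpha_1\wedge\dots\wedge\alpha_n)=\sum_{\varsigma\in\mathfrak S_n}\operatorname{sgn}(\varsigma)\,\alpha_{\varsigma(1)}\otimes\dots\otimes\alpha_{\varsigma(n)}.\]

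\begin{thm}\label{trace}
If $\omega$ is $\fX$-integral, then $\Alt(\omega)$ lies in the image of
\[H^0(\fY,\mathbb L^{\otimes n})\longrightarrow(\Omega^1_{E/K})^{\otimes n}.\]
\end{thm}

\begin{proof}
Put $P=\fX\times_W\fY$, with projections $p_1,p_2$. The scheme $P$ is smooth over $\fY$, hence regular. Therefore the direct image $\mathcal K$ of $\cO_\Gamma$ under the finite morphism $\Gamma\to P$ is a perfect complex. Multiplication by $\omega$ is a morphism $\tau:\mathcal K\to\mathcal K\otimes p_1^*\omega_{\fX/W}$.

The cotangent complex of $P/\fX$ is $p_2^*\mathbb L$, so we have the Atiyah class $\mathrm{at}:\mathcal K\to\mathcal K\otimes p_2^*\mathbb L[1]$ (cf.\ \cite[IV.2.3]{Il}). Consider
\[\operatorname{tr}(\tau\circ\mathrm{at}^n)\in H^n(P,\ p_1^*\omega_{\fX/W}\otimes p_2^*\mathbb L^{\otimes n}).\]
The morphism $p_2$ is smooth and proper, so it has a trace map $Rp_{2*}p_1^*\omega_{\fX/W}\to\cO_\fY[-n]$. Applying it, we obtain a class $c\in H^0(\fY,\mathbb L^{\otimes n})$.

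We compute $c$ at the generic point of $\fY$. There $\mathcal K$ is the structure sheaf of the $E$-point of $\fX_E$ defined by $\pi$. Let $t_1,\dots,t_n$ be \'etale coordinates at the generic point of $\fX_K$, and write $\omega=a\,\pi^*(dt_1\wedge\dots\wedge dt_n)$ with $a\in E$. Near its support, $\mathcal K$ is resolved by the Koszul complex with differential $\sum(t_i-\pi^*t_i)\iota_i$, where the $\iota_i$ are the contraction operators.

The Atiyah class is obtained by applying $d_{P/\fX}$ to the entries of this differential. Thus it is $\pm\sum\iota_i\otimes\pi^*dt_i$. Since the $\iota_i$ anticommute,
\[\tau\circ\mathrm{at}^n=\pm\,(\iota_1\cdots\iota_n\otimes dt_1\wedge\dots\wedge dt_n)\otimes a\Alt\bigl(\pi^*(dt_1\wedge\dots\wedge dt_n)\bigr).\]
The composite of the two traces sends the first factor, up to sign, to the residue of $dt_1\wedge\dots\wedge dt_n$ with respect to the parameters $t_i-\pi^*t_i$. This residue is $1$. Hence $c$ restricts to $\pm\Alt(\omega)$.
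\end{proof}

\begin{cor}\label{KS}
Suppose that $n!$ is invertible in $W$ and that $\omega$ is $\fX$-integral. Let $\mathcal F$ be a locally free sheaf on $\fY$, with a map $\Omega^1_{\fY/W}\to\mathcal F$ which is an isomorphism on $\fY_K$. Let $\theta\in H^1(\fY_K,T_{\fY_K})$ be the Kodaira--Spencer class of a flat deformation of $\fY$ over $W[\epsilon]/(\epsilon^2)$. Then $\omega$ is regular on $\fY_K$, and for $0\leq j\leq n$ the $j$-fold contraction $\theta^j\con\omega$ lies in the image of
\[H^j(\fY,\textstyle\bigwedge^{n-j}\mathcal F)\longrightarrow H^j(\fY_K,\Omega^{n-j}_{\fY_K}).\]
\end{cor}

\begin{proof}
Take $c\in H^0(\fY,\mathbb L^{\otimes n})$ mapping to $\Alt(\omega)$. Since $\fY_K$ is smooth, $c|_{\fY_K}$ is a section of a locally free sheaf. Hence $\omega$ is regular on $\fY_K$ and $c|_{\fY_K}=\Alt(\omega)$.

The deformation is classified by a morphism $\mathbb L\to\cO_\fY[1]$, which restricts to $\pm\theta$ on $\fY_K$. Apply this morphism to the first $j$ factors of $c$, apply $\mathbb L\to\mathcal F$ to the others, and take the exterior product. The resulting element of $H^j(\fY,\bigwedge^{n-j}\mathcal F)$ restricts to $\pm(n-j)!\,\theta^j\con\omega$.
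\end{proof}

The following consequence is not needed later. It is a higher dimensional version of the smoothness of the minimal regular model of a curve with good reduction.

\begin{cor}
Let $\fY$ be a regular proper flat $W$-scheme whose generic fiber has dimension $n$ and birational good reduction. Suppose that $\omega_{\fY/W}^m$ is globally generated for some $m$ such that $m\cdot n!$ is invertible in $W$. Then $\fY$ is smooth over $W$.
\end{cor}

\begin{proof}
Let $\fX$ be a smooth proper birational model. Take $x\in\fY$ and a global section $s$ of $\omega_{\fY/W}^m$ which generates it at $x$. On a connected affine \'etale neighborhood $\fY_1$ of $x$, we have $s=\omega^m$ for a generator $\omega$ of $\omega_{\fY_1/W}$. By Lemma \ref{pull}.1, $\omega$ is $\fX$-integral. By Theorem \ref{trace}, $n!\,\omega$ lies in the image of $\Omega^n_{\fY_1/W}\to\omega_{\fY_1/W}$. Since $\fY_1/W$ is a local complete intersection, this image is the Jacobian ideal times $\omega_{\fY_1/W}$. Hence the Jacobian ideal is the unit ideal.
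\end{proof}

\section{Existence of an orbifold of general type controlling good reduction}\label{orbsec}

In this section, we prove Theorem \ref{introorb}. Let $T$ be a geometrically integral variety over a number field $F$. Let $f:X\to T$ be a smooth projective morphism with geometrically connected fibers of dimension $n$. Recall that $\Var(f)$ is the least transcendence degree over $\overline F$ of an algebraically closed field over which the geometric generic fiber is defined up to birational equivalence. \emph{We assume that the geometric generic fiber has a good minimal model and that $\Var(f)>0$.}

\begin{dfn}\label{chart}
Let $\fZ$ be a smooth projective scheme of relative dimension $r$ over the ring $O_S$ of $S$-integers of $F$. Let $\fD$ be a relative simple normal crossing divisor, $L$ a line bundle, and $\sigma$ a section of $\Sym^N\Omega^1_{\fZ/O_S}(\log\fD)\otimes L^{-1}$.
\begin{enumerate}
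\item A \emph{chart} is an open subscheme $U\subset\fZ$, together with a trivialization of $L|_U$ and \'etale coordinates $z_1,\dots,z_r$, such that $\fD\cap U=\{z_1\cdots z_k=0\}$. We put $\delta_i=z_i\partial/\partial z_i$ for $i\leq k$ and $\delta_i=\partial/\partial z_i$ for $i>k$.
\item For $\mathbf m\in\mathbb Z_{\geq0}^k$, put $\xi_{\mathbf m}=\sum m_i\delta_i$. We regard $\sigma$ as a polynomial function on tangent vectors, and define $c_{\mathbf m,J}\in\cO(U)$ by
\[\sigma\Bigl(\lambda\xi_{\mathbf m}+\sum_{i=1}^r\eta_i\delta_i\Bigr)=\sum_{|J|\leq N}c_{\mathbf m,J}\,\lambda^{N-|J|}\eta^J.\]
\item Let $y$ be an $F$-point outside $\fD$ whose reduction at $\fp\notin S$ lies in $U$. Its \emph{contact vector} at $\fp$ is $\mathbf m=(\ord_\fp z_i(y))_{i\leq k}$. Thus $|\mathbf m|=\sum m_i$ is the intersection multiplicity of $y$ and $\fD$ at $\fp$.
\end{enumerate}
We write $Z$ and $D$ for the generic fibers of $\fZ$ and $\fD$.
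\end{dfn}

\begin{prop}\label{sigma}
After replacing $F$ by a finite extension, there exist
\begin{itemize}
\item data $(S,\fZ,\fD,L,\sigma)$ as in Definition \ref{chart}, with $r\geq\Var(f)$, $N\geq1$, $L$ ample, and $\sigma\neq0$, and
\item a dense open subset $T^\circ\subset T$ and a dominant morphism $\varphi:T^\circ\to Z\setminus D$,
\end{itemize}
with the following property. Let $t\in T^\circ(F)$ and $\fp\notin S$, and suppose that $X_t$ has birational good reduction at $\fp$. Let $\mathbf m$ be the contact vector of $y=\varphi(t)$ in a chart containing its reduction at $\fp$. Then
\begin{equation}\label{estimate}
\ord_\fp c_{\mathbf m,J}(y)\geq N-|J|\qquad\text{for all }J.
\end{equation}
\end{prop}

\begin{proof}
In Steps 1--3 we work over $\overline F$. Steps 1 and 2 are the construction of Viehweg and Zuo \cite{VZ}, in the form that we need.

\medskip\noindent\emph{Step 1: a root of a pluricanonical form.}
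By the definition of $\Var(f)$, there are a generically finite dominant morphism $T'\to T$, a dominant rational map $T'\dashrightarrow B$, and a projective family $X^\natural\to B$ of maximal variation, such that the pull-backs of $X$ and $X^\natural$ are birational over the generic point of $T'$. We shall replace $B$ by alterations several times, each time enlarging $T'$.

By \cite[Theorem 0.3]{AK}, we may assume that $B$ is smooth and projective, and that $X^\natural\to B$ is weakly semistable with respect to a simple normal crossing divisor $D_B$. Thus this morphism is log smooth and saturated, and the log structure is trivial over $B\setminus D_B$. The variety $X^\natural$ is normal, the fibers are equidimensional, and $\omega_{X^\natural/B}=\Omega^n_{X^\natural/B}(\log)$. These properties persist under base change to a smooth alteration of $B$, equipped with a simple normal crossing divisor containing the inverse image of $D_B$ (cf.\ \cite[\S6]{AK}).

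For a family of maximal variation whose geometric generic fiber has a good minimal model, the direct image of some power of the relative canonical sheaf is big (\cite[Theorem 1.1]{Kaw} and \cite[Theorem 3.5]{Vi}; for fibers of general type, \cite{Ko}). We apply this to a resolution of $X^\natural$ and multiply sections. This gives $m\geq1$, an ample line bundle $H$ on $B$, and a nonzero section
\[s\in H^0\bigl(X^\natural,\ \Omega^n_{X^\natural/B}(\log)^{\otimes m}\otimes H^{-1}\bigr).\]
A priori $s$ is defined over the complement of a subset of codimension $2$ in $B$, but it extends by normality and equidimensionality.

We alter $B$ so that the pull-back of $H$ becomes $A^m$ for a big line bundle $A$. We then extract an $m$-th root of $s$ on the geometric generic fiber, choose an irreducible component, and apply \cite{AK} again. We obtain a second weakly semistable family $g:Y\to B$ with geometrically connected fibers, for the same divisor $D_B$. We also obtain a dominant generically finite rational map $\pi:Y\dashrightarrow X^\natural$ over $B$ and a section
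\[\omega\in H^0\bigl(Y,\ \Omega^n_{Y/B}(\log)\otimes A^{-1}\bigr),\qquad\omega^m=\pi^*s.\]
The section $\omega$ is regular because $Y$ is normal and $\pi$ is a morphism of log schemes in codimension $1$.

\medskip\noindent\emph{Step 2: a symmetric differential on $B$.}
The sheaves $R^jg_*\Omega^i_{Y/B}(\log)$ are locally free. The sheaves $\mathcal E^j=R^jg_*\Omega^{n-j}_{Y/B}(\log)$ are the graded pieces of the canonical extension of a polarizable variation of Hodge structure (cf.\ \cite[\S\S6--7]{IKN}). Their Higgs field
\[\theta:\mathcal E^j\to\mathcal E^{j+1}\otimes\Omega^1_B(\log D_B)\]
is, up to sign, contraction with the Kodaira--Spencer class.

Let $\ell\geq0$ be maximal with $\theta^\ell(\omega)\neq0$, and let $\mathcal N\subset\mathcal E^\ell$ be the kernel of $\theta$. After a modification of $B$, we may assume that $\mathcal N$ is a subbundle. Then $\theta^\ell(\omega)$ is a nonzero section of $\Sym^\ell\Omega^1_B(\log D_B)\otimes\mathcal N\otimes A^{-1}$.

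The dual of the kernel of the Higgs field is weakly positive (\cite{Zu}, \cite{Br}). Choose an ample line bundle $H_1$ and $a\geq1$ such that $A^a\otimes H_1^{-1}$ is big. By weak positivity, $\Sym^{ab}\mathcal N^\vee\otimes H_1^b$ is generically generated by global sections for some $b\geq1$. For a suitable such section $\psi$, the formula
\begin{equation}\label{sigmaB}
\sigma_B(\zeta)=\psi\bigl(\theta(\zeta)^\ell\omega\bigr)\qquad(\zeta\text{ a tangent vector})
\end{equation}
defines a nonzero section of $\Sym^{ab\ell}\Omega^1_B(\log D_B)\otimes P^{-1}$, where $P=(A^a\otimes H_1^{-1})^b$ is big. Since $\dim B>0$, the bundle $P^{-1}$ has no nonzero section. Hence $\ell\geq1$.

\medskip\noindent\emph{Step 3: descent.}
We may assume that $\overline F(T')/\overline F(T)$ is Galois, with group $G$ of order $e$. Let $E\subset\overline F(T')$ be the compositum of the conjugates of $\overline F(B)$. We choose a smooth projective model $Z$ of $E^G\subset\overline F(T)$ and a simple normal crossing divisor $D\subset Z$ such that:
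\begin{itemize}
\item the normalization $q:Z^+\to Z$ of $Z$ in $E$ is \'etale over $Z\setminus D$;
\item the conjugate rational maps $\beta_h:Z^+\dashrightarrow B$ $(h\in G)$ are morphisms;
\item $\beta_h^{-1}(D_B)\subset q^{-1}(D)$ for all $h$.
\end{itemize}
To obtain $Z$, normalize the closure of the image of $T'$ in $\prod_{h\in G}B$, divide by $G$, and take a log resolution. We have a dominant rational map $\varphi:T\dashrightarrow Z$, and $\dim Z\geq\dim B=\Var(f)$.

Each $\beta_h$ is dominant, and $(\beta_h)_h$ is birational onto its image. Hence $P^+=\bigotimes_h\beta_h^*P$ is big. Choose an ample line bundle $L_0$ on $Z$ and a nonzero section $\rho_0$ of $(P^+)^{d}\otimes q^*L_0^{-1}$ for some $d\geq1$.

In codimension $1$, the logarithmic forms on $(Z^+,q^{-1}D)$ are the sections of $q^*\Omega^1_Z(\log D)$. Therefore the product of the $G$-conjugates of $\rho_0\prod_h(\beta_h^*\sigma_B)^d$ descends to a nonzero section $\sigma$ of $\Sym^N\Omega^1_Z(\log D)\otimes L^{-1}$, where $L=L_0^e$ and $N\geq1$. We have
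\begin{equation}\label{product}
q^*\sigma=\rho\prod_{h\in G}(\beta_h^*\sigma_B)^{de},\qquad\rho\in H^0\bigl(Z^+,(P^+)^{de}\otimes q^*L^{-1}\bigr).
\end{equation}

\medskip\noindent\emph{Step 4: spreading out.}
We enlarge $F$ so that all these objects are defined over $F$. We choose a dense open subset $T^\circ\subset T$ over which $T'\to T$ is a $G$-torsor, and over which $\varphi$ and $T'\dashrightarrow Z^+$ are morphisms, with $\varphi(T^\circ)\cap D=\emptyset$. We also require the following for each point $t'\in T'$ over a point $t\in T^\circ$, with image $b\in B$. The birational map of Step 1 specializes to a birational map between $X_t$ and $X^\natural_b$ over the residue field of $t'$, and $\pi$ specializes to a dominant map $Y_b\dashrightarrow X_b^\natural$.

Next we choose $S$ such that $n!\,e$ is invertible in $O_S$ and $F/\Q$ is unramified outside $S$. Enlarging $S$, we spread out $Z,Z^+,B,X^\natural,Y$ to projective $O_S$-schemes $\fZ,\fZ^+,\mathfrak B,\fX^\natural,\fY$. We also spread out the divisors, morphisms, bundles, and sections on them considered above. We may assume the following:
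\begin{itemize}
\item $\fZ$ and $\mathfrak B$ are smooth, with relative simple normal crossing divisors $\fD$ and $\fD_B$, and $\beta_h^{-1}(\fD_B)\subset q^{-1}(\fD)$;
\item $q$ is finite, and over $\fZ\setminus\fD$ it is a torsor under a quotient of $G$;
\item $\fX^\natural$ and $\fY$ are log smooth and saturated over $\mathfrak B$;
\item the sheaves $R^jg_*\Omega^i_{\fY/\mathfrak B}(\log)$ are locally free, hence compatible with base change, and $\mathcal N\subset\mathcal E^\ell$ is a subbundle.
\end{itemize}

\medskip\noindent\emph{Step 5: arcs through $y$.}
Let $t,\fp,y,\mathbf m$ be as in the statement. Put $W=W_\fp$, with field of fractions $K$. The residue characteristic $p$ is a uniformizer of $W$. Fix a smooth proper $W$-scheme $\fX$ such that $\fX_K$ is birational to $X_t\otimes K$.

The residue field of $W$ is infinite, so a polynomial which is integral on $W^r$ has integral coefficients. Hence it suffices to show that
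\begin{equation}\label{goal}
\sigma\Bigl(p^{-1}\xi_{\mathbf m}+\sum\eta_i\delta_i\Bigr)(y)\in W\qquad\text{for all }\eta\in W^r.
\end{equation}
Given $\eta$, let $\alpha:\Spec W[[u]]\to\fZ$ be the morphism which restricts to $y$ on $\{u=p\}$ and satisfies
\[\alpha^*z_i=\begin{cases}p^{-m_i}z_i(y)\,u^{m_i}\bigl(1+\eta_i(u-p)\bigr)&(i\leq k),\\ z_i(y)+\eta_i(u-p)&(i>k).\end{cases}\]
It exists because the coordinates are \'etale. At $u=p$, the vector $d\alpha(\partial/\partial u)$ is the one appearing in \eqref{goal}. Moreover, $\alpha^{-1}(\fD)\subset\{u=0\}$.

Put $u=w^e$. By Abhyankar's lemma and the finiteness of $q$, the arc $\alpha$ lifts to $\alpha^+:\Spec W[[w]]\to\fZ^+$. Put $W'=W[[w]]/(w^e-p)$, with field of fractions $K'$.

Fix $h\in G$ and put $\gamma=\beta_h\circ\alpha^+$. Let $b\in\mathfrak B(W')$ be the restriction of $\gamma$ to $\Spec W'$, and let $\zeta=d\gamma(\partial/\partial u)$, a tangent vector at $b_{K'}$. By \eqref{product}, it suffices to show that $\sigma_B(\zeta)$ lies in the lattice $b^*P^{-1}$. By \eqref{sigmaB}, and since $\mathcal N$ is a subbundle, this will follow from
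\begin{equation}\label{goal2}
\theta(\zeta)^\ell\omega_b\in b^*\mathcal E^\ell.
\end{equation}
Here $\omega_b$ is the restriction of $\omega$ to $\fY_b$, and we have trivialized $b^*A$ over $W'$.

\medskip\noindent\emph{Step 6: proof of \eqref{goal2}.}
Give $\Spec W[[w]]$ the log structure defined by $w$. Then $\gamma$ is a morphism of log schemes. The pull-back $\fY_\gamma$ is log smooth over $W[[w]]$, hence log regular. By \cite[Theorem 5.10]{Ni}, there is a log blow-up $\fY'_\gamma\to\fY_\gamma$ such that $\fY'_\gamma$ is regular; equivalently, its characteristic monoids are free. The scheme $\fY'_\gamma$ is still log smooth over $W[[w]]$. It is flat over $W[[w]]$, since the log structure of the base has rank at most one.

Put $\fY'=\fY'_\gamma\otimes_{W[[w]]}W'$. The induced log structure on $W'$ is the standard one. Thus $\fY'$ is log regular with free characteristic monoids, so it is regular. Its generic fiber is that of $\fY_b$. It is a log blow-up of the log regular scheme $\fY_b$, so the derived direct image of $\cO_{\fY'}$ is $\cO_{\fY_b}$ by \cite[Theorem 11.3]{Kat}. The projection formula then gives
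\begin{equation}\label{lattice}
H^\ell\bigl(\fY',\Omega^{n-\ell}_{\fY'/W'}(\log)\bigr)=b^*\mathcal E^\ell.
\end{equation}

We now regard $\fY'$ as a scheme over $W$ rather than $W'$. The ring $W[[w]]/(w^e-p)^2$ is free over $W[\epsilon]/(\epsilon^2)$, where $\epsilon=u-p$. Hence the restriction of $\fY'_\gamma$ to this ring is a flat deformation of the $W$-scheme $\fY'$. On the generic fiber, its class is the Kodaira--Spencer class of $g$ in the direction $\zeta$.

We claim that $\omega_b$ is $\fX$-integral. Since $p\nmid e$, every $G$-torsor over $K$ splits over $K'$. Thus all points of $T'$ over $t$ are $K'$-rational. One of them maps to $b_{K'}$, because $G$ acts transitively on the fibers of $q$. By Step 4, $\fX_{K'}$ is therefore birational to the generic fiber of $\fX^\natural_b$, and we obtain a dominant rational map
\[\fY'_K\dashrightarrow\fX_{K'}\to\fX_K.\]
By Lemma \ref{pull}.2 over $W'$, the restriction $s_b$ of $s$ is a regular $m$-canonical form on $\fX\otimes_WW'$. The scheme $\Gamma$ of Definition \ref{integral} maps to $\fX\otimes_WW'$, and $\omega_b^m$ is the pull-back of $s_b$. This proves the claim.

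Now apply Corollary \ref{KS} with $\mathcal F=\Omega^1_{\fY'/W'}(\log)$ and $j=\ell$. In view of \eqref{lattice}, we obtain \eqref{goal2}.
\end{proof}

We next convert \eqref{estimate} into an orbifold structure. Let $V$ be a smooth complex projective variety, and $\Delta=\sum(1-b_\nu)D_\nu$ a $\Q$-divisor with simple normal crossing support and $b_\nu\in[0,1]$. The orbifold cotangent bundle of $(V,\Delta)$ is defined on an adapted finite cover of $V$, and its determinant is the pull-back of $K_V+\Delta$. At the generic point of $D_\nu=\{x_1=0\}$, it is generated by $x_1^{b_\nu}d\log x_1,dx_2,\dots,dx_r$. We use the following results.

\begin{prop}[Campana--P\u{a}un {\cite[Theorems 7.11 and 1.3]{CP}}]\label{CPthm}
\leavevmode
\begin{enumerate}
\item If the pull-back of a big line bundle on $V$ injects into a tensor power of the orbifold cotangent bundle, then $K_V+\Delta$ is big.
\item If $K_V+\Delta$ is pseudo-effective, then every torsion-free quotient of such a tensor power has nonnegative degree on the pull-back of every movable curve class of $V$.
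\end{enumerate}
\end{prop}

\begin{thm}\label{orb}
Keep the notation of Proposition \ref{sigma}, and put $C=Nr^{N-1}$. For every $M\geq1$, there exist
\begin{itemize}
\item a birational morphism $\mu:Z'\to Z$ from a smooth projective variety, such that $D'=(\mu^{-1}D)_{\mathrm{red}}=\sum D'_\nu$ has simple normal crossings,
\item rational numbers $b_\nu\in[0,1]$, and
\item a finite set $S'\supset S$ and a model of $(Z',D')$ over $O_{S'}$,
\end{itemize}
such that the following hold for $\Delta=\sum(1-b_\nu)D'_\nu$.
\begin{enumerate}
\item $K_{Z'}+\Delta$ is big, and $C(K_{Z'}+\Delta)-\mu^*L$ is pseudo-effective.
\item Let $t\in T^\circ(F)$ be such that $\mu$ is an isomorphism over $y=\varphi(t)$. Let $\fp\notin S'$ be a place of birational good reduction of $X_t$ with $0<(y\cdot D)_\fp<M$. Then $\sum_\nu b_\nu\,(y\cdot D'_\nu)_\fp\geq1$.
\end{enumerate}
\end{thm}

\begin{proof}
Cover $\fZ$ by finitely many charts. For each chart and each $\mathbf m$ with $0<|\mathbf m|<M$, fix an index $i$ with $m_i>0$, and consider the rational functions
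\begin{equation}\label{functions}
\bigl(z_j^{m_i}/z_i^{m_j}\bigr)^{\pm1}\quad(j\leq k),\qquad c_{\mathbf m,J}^{\,m_i}\big/z_i^{N-|J|}\quad(|J|\leq N).
\end{equation}
These are finite in number. Choose $\mu$ so that all of them become morphisms $Z'\to\mathbb P^1$. Choose $S'$ so that $\mu$ and these morphisms extend to a smooth projective model of $Z'$ over $O_{S'}$, on which the inverse image of $\fD$ is the closure of $D'$.

Take coordinates $x_1,\dots,x_r$ at the generic point of $D'_\nu=\{x_1=0\}$, and write $\ord_\nu$ for the order along $D'_\nu$. Expand $\mu^*\sigma$ in $d\log x_1,dx_2,\dots,dx_r$. Let $b_\nu$ be the largest $b\in[0,1]$ such that, for every $j$, the coefficients of the monomials of degree $j$ in $d\log x_1$ have order at least $jb$. The value $b=0$ satisfies this condition, and $b_\nu$ is rational.

By construction, $\mu^*\sigma$ injects the pull-back of the big line bundle $\mu^*L$ into the $N$-th tensor power of the orbifold cotangent bundle of $(Z',\Delta)$. Hence $K_{Z'}+\Delta$ is big by Proposition \ref{CPthm}.1. The determinant of this tensor power is the pull-back of $C(K_{Z'}+\Delta)$. Apply Proposition \ref{CPthm}.2 to the quotient by the saturation of the image. It shows that $C(K_{Z'}+\Delta)-\mu^*L$ is nonnegative on movable classes, so this class is pseudo-effective by \cite{BDPP}. This proves assertion 1.

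We prove assertion 2. Take one of our charts containing the reduction of $y$, and let $\mathbf m$ be the contact vector. By \eqref{estimate}, the corresponding functions \eqref{functions} take $\fp$-integral values at $y$. Since they are morphisms to $\mathbb P^1$, they are regular at the reduction of $y$ in the model of $Z'$. Hence they are regular along each $D'_\nu$ with $(y\cdot D'_\nu)_\fp>0$. For such $\nu$, put $a_\nu=\ord_\nu(z_i)/m_i$. We obtain
\begin{equation}\label{orders}
\ord_\nu(z_j)=a_\nu m_j\quad(j\leq k),\qquad\ord_\nu(c_{\mathbf m,J})\geq(N-|J|)\,a_\nu.
\end{equation}
Computing $m_i=\ord_\fp z_i(y)$ on the model of $Z'$, we find
\[\textstyle\sum_\nu a_\nu\,(y\cdot D'_\nu)_\fp=1.\]
In particular $a_\nu\leq1$. It remains to show that $b_\nu\geq a_\nu$.

Let $R$ be a ramified extension of the local ring of $D'_\nu$ which contains $x_1^{a_\nu}$, and put $\Lambda=\sum R\delta_j$. The vectors $d\mu(\partial/\partial x_j)$ with $j\geq2$ lie in $\Lambda$. By the first part of \eqref{orders},
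\[d\mu(x_1\partial/\partial x_1)\in a_\nu\xi_{\mathbf m}+x_1\Lambda.\]
Let $\Lambda'$ be the lattice spanned by $x_1^{1-a_\nu}\partial/\partial x_1$ and the $\partial/\partial x_j$ with $j\geq2$. Since $a_\nu\leq1$, the map $d\mu$ sends $\Lambda'$ into $Rx_1^{-a_\nu}\xi_{\mathbf m}+\Lambda$. By the second part of \eqref{orders}, $\sigma$ takes values in $R$ on this module. Thus $\mu^*\sigma$ is integral on $\Lambda'$. As the residue field of $R$ is infinite, this says that $b_\nu\geq a_\nu$.
\end{proof}

\begin{rem}
The model $Z'$ depends on $M$, but the constant $C$ does not. This will allow us to discard the places of large contact order.
\end{rem}

\section{The Shafarevich conjecture in families}\label{famsec}

In this section, we prove Theorem \ref{introfamily}. Heights are taken relative to the number field $F$, and $S$ contains the archimedean places. For an effective divisor $D$ and a point $y\notin D$, we write
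\[N_S(D,y)=\sum_{\fp\notin S}(y\cdot D)_\fp\log N\fp,\qquad N^{(1)}_S(D,y)=\sum_{\fp\notin S}\min\{1,(y\cdot D)_\fp\}\log N\fp.\]
Recall that $N_S(D,y)\leq h_D(y)+O(1)$.

We need the truncated inequality of \cite{Vo2} for rational points. In order to depend on (V) alone, we derive it by applying (V) to an auxiliary variety. The idea goes back to Vojta's treatment of the $abc$ conjecture in \cite{Vo3}.

\begin{lem}\label{trunc}
Assume (V). Let $Z$ be a smooth projective geometrically connected $F$-variety, $D=\sum_{i=1}^dD_i$ a simple normal crossing divisor, $A$ a big divisor, and $\varepsilon>0$. Then, for $y\in Z(F)$ outside a proper closed subset,
\[h_{K_Z+D}(y)\leq N_S^{(1)}(D,y)+\varepsilon h_A(y)+O(1).\]
\end{lem}

\begin{proof}
Enlarging $S$ changes $N^{(1)}_S$ by a bounded amount. Hence we may assume that $O_S$ is a principal ideal domain with infinitely many units, and that $Z$ has a smooth projective model $\fZ$. Let $\fD_i$ be the closure of $D_i$. Let $\mathfrak P\to\fZ$ be the $\Gm^d$-torsor of trivializations of the line bundles $\cO(\fD_i)$. The canonical sections define functions $s_i$ on $\mathfrak P$, and $(s_i):\mathfrak P_F\to\mathbb A^d$ is smooth.

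Fix $M\geq1$ and put $I=\{0,\dots,M\}^d\setminus\{0\}$. Define $\mathfrak Q\subset\mathfrak P\times\mathbb A^I$ by the equations
\[s_i=\prod_{a\in I}w_a^{a_i}\qquad(1\leq i\leq d).\]
The variety $\mathfrak Q_F$ is smooth over $\mathbb A^I$. Its dense open subset $\{\prod w_a\neq0\}$ is $Q^\circ=(Z\setminus D)\times\Gm^I$.

Choose a smooth projective compactification $V$ of $\mathfrak Q_F$ on which the projection to $Z$ and the maps $w_a$ to $\mathbb P^1$ are morphisms. Let $E=V\setminus\mathfrak Q_F$, and let $E_a$ be the closure of $\{w_a=0\}\subset\mathfrak Q_F$. We may assume that $E+\sum E_a$ is a simple normal crossing divisor. The exterior product of a logarithmic top form on $(Z,D)$ with $\bigwedge_a d\log w_a$ is logarithmic on $(V,E+\sum E_a)$. Since $E_a\leq w_a^*(0)$, we obtain, for $x=(y,w)\in Q^\circ(F)$,
\[h_{K_Z+D}(y)\leq h_{K_V+E}(x)+\sum_ah(w_a)+O(1).\]

If $x\in\mathfrak Q(O_S)$, then $N_S(E,x)=O(1)$. The function $h_A(y)+\sum h(w_a)$ is a height for a big divisor on $V$. Thus, for $\delta>0$, (V) gives a proper closed subset $\Sigma\subset Q^\circ$ such that
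\begin{equation}\label{aux}
h_{K_Z+D}(y)\leq(1+\delta)\sum_ah(w_a)+\delta h_A(y)+O(1)
\end{equation}
for all $x\in\mathfrak Q(O_S)$ lying in $Q^\circ\setminus\Sigma$.

Let $y\in(Z\setminus D)(F)$. For each $\fp\notin S$, write the vector $((y\cdot D_i)_\fp)_i$ as a sum of $\lceil\max_i(y\cdot D_i)_\fp/M\rceil$ elements of $I$. Let $n_{a,\fp}$ be the number of times that $a$ occurs in this sum, and let $w_a$ generate the ideal $\prod_\fp\fp^{n_{a,\fp}}$. Then $(y,w)\in\mathfrak Q(O_S)$. By the unit theorem, we can choose $w_a$ such that $h(w_a)\leq\sum_\fp n_{a,\fp}\log N\fp+O(1)$. Therefore
\begin{equation}\label{aux2}
\sum_ah(w_a)\leq N^{(1)}_S(D,y)+\frac1Mh_D(y)+O(1).
\end{equation}

Consider the intersection of the translates of $\Sigma$ by $(O_S^\times)^I$. It is already the intersection of finitely many translates. Since $(O_S^\times)^I$ is Zariski dense in $\Gm^I$, it has the form $Z_0\times\Gm^I$ with $Z_0\subsetneq Z\setminus D$ closed. Hence, if $y\notin Z_0$, we can move $(y,w)$ out of $\Sigma$ by one of finitely many fixed unit vectors. This preserves integrality and \eqref{aux2}.

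Finally, $N^{(1)}_S(D,y)\leq h_D(y)+O(1)$. Outside a proper closed subset, $h_D$ is at most a constant multiple of $h_A$, up to $O(1)$. The lemma follows from \eqref{aux} and \eqref{aux2} by taking $M$ large and $\delta$ small.
\end{proof}

The next statement is an inequality of Szpiro type.

\begin{thm}\label{szpiro}
Assume (V). Let $f:X\to T$ be as in Section \ref{orbsec}, and let $F,\varphi,L,C$ be as in Proposition \ref{sigma} and Theorem \ref{orb}. Then, for $t\in T^\circ(F)$ outside a proper closed subset,
\[h_L(\varphi(t))\leq4C\cond(X_t)+O(1).\]
\end{thm}

\begin{proof}
Since $L$ is ample, there is $C_1>0$ with $h_D\leq C_1h_L+O(1)$ on $Z$. Choose $M\geq8CC_1$, and apply Theorem \ref{orb}. Put $y=\varphi(t)$. Each inequality below holds for $y$ outside a proper closed subset of $Z$, which suffices because $\varphi$ is dominant.

By Theorem \ref{orb}.1, the class $2C(K_{Z'}+\Delta)-\mu^*L$ is big. Hence
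\[h_L(y)\leq2C\,h_{K_{Z'}+\Delta}(y)+O(1).\]
We have $h_{K_{Z'}+\Delta}=h_{K_{Z'}+D'}-\sum b_\nu h_{D'_\nu}+O(1)$. Lemma \ref{trunc}, applied to $(Z',D')$ with $A=\mu^*L$, gives
\[h_{K_{Z'}+\Delta}(y)\leq\sum_{\substack{\fp\notin S'\\(y\cdot D)_\fp>0}}\Bigl(1-\sum_\nu b_\nu\,(y\cdot D'_\nu)_\fp\Bigr)\log N\fp+\frac{h_L(y)}{8C}+O(1).\]
Each term of the sum is at most $\log N\fp$. We distinguish three kinds of places.
\begin{itemize}
\item The places at which $X_t$ does not have birational good reduction contribute at most $\cond(X_t)$.
\item The places with $(y\cdot D)_\fp\geq M$ contribute at most $h_D(y)/M+O(1)$, hence at most $h_L(y)/(8C)+O(1)$.
\item The remaining terms are nonpositive, by Theorem \ref{orb}.2.
\end{itemize}
Therefore $h_L(y)\leq2C\cond(X_t)+\frac12h_L(y)+O(1)$.
\end{proof}

\begin{thm}\label{family}
Assume (V). Let $T$ be a scheme of finite type over a number field $F$. Let $f:X\to T$ be a smooth projective morphism whose geometric fibers are connected and have good minimal models. Let $S$ be a finite set of places, and let $\Sigma$ be the set of $t\in T(F)$ such that $X_t$ has birational good reduction outside $S$. Then the $X_t$, $t\in\Sigma$, form finitely many birational classes over $\overline F$.
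\end{thm}

\begin{proof}
We use Noetherian induction. We may assume that $T$ is integral and affine, and that $\Sigma$ is dense in $T$. Then $T$ is geometrically integral.

Suppose that $\Var(f)>0$. Birational good reduction is preserved by extension of $F$, so we may enlarge $F$ and apply Theorem \ref{szpiro}. The function $\cond(X_t)$ is bounded on $\Sigma$. By Northcott's theorem, $\varphi$ takes only finitely many values on a dense subset of $T$. This is impossible, since $\varphi$ is dominant and $\dim Z>0$.

Hence $\Var(f)=0$. The fibers over the $\overline F$-points of some dense open subset of $T$ are then birational to one another. We apply the induction hypothesis to the complement.
\end{proof}

\section{An application to varieties of general type}\label{gensec}

In this section, we prove Theorem \ref{intromain}. We first control the forms of a given variety.

\begin{lem}\label{twist}
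Let $X_0$ be a smooth projective geometrically connected variety of general type over a number field $F$, and $S$ a finite set of places. Consider the smooth projective $F$-varieties $X$ which are birational to $X_0$ over $\overline F$ and have birational good reduction outside $S$. They form finitely many birational classes over $F$.
\end{lem}

\begin{proof}
The group $G$ of birational automorphisms of $X_{0,\overline F}$ is finite. Choose $m$ such that $|mK_{X_0}|$ defines a birational map. Then $G$ acts faithfully on the space of $m$-canonical forms. Enlarge $S$ so that $|G|$ is invertible in $O_S$ and $X_0$ has good reduction outside $S$.

Let $\phi:X_{\overline F}\dashrightarrow X_{0,\overline F}$ be a birational map. Its field of definition has degree at most $|G|$ over $F$. We claim that this field is unramified at every $\fp\notin S$.

Put $W=W_\fp$, with field of fractions $K$, and fix any $F$-embedding $\overline F\to\overline K$. Take smooth proper birational models $\fX$ and $\fX_0$ over $W$. Take a finite Galois extension $K'/K$, with valuation ring $W'$, over which $\phi$ is defined. By Lemma \ref{pull}.1, applied in both directions, $\phi$ induces an isomorphism
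\[H^0(\fX_0,\omega^m_{\fX_0/W})\otimes_WW'\cong H^0(\fX,\omega^m_{\fX/W})\otimes_WW'.\]
Every $\iota\in\operatorname{Gal}(K'/K)$ acts trivially on the residue field of $W'$. Hence $\iota(\phi)\circ\phi^{-1}\in G$ acts on the left-hand lattice, and acts trivially modulo the maximal ideal. Its order is invertible in $W'$, so it acts trivially on the lattice. Thus $\iota(\phi)=\phi$, which proves the claim.

By the Hermite--Minkowski theorem, all the varieties $X$ become birational to $X_0$ over a single finite Galois extension $F'/F$. Their birational classes over $F$ inject into the finite set $H^1(\operatorname{Gal}(F'/F),\operatorname{Bir}(X_{0,F'}))$.
\end{proof}

\begin{thm}\label{main}
Assume (V). Let $F$ be a number field, $S$ a finite set of places, $n\geq1$, and $v>0$. Up to birational equivalence over $F$, there are only finitely many smooth projective geometrically connected $F$-varieties $X$ of general type such that $\dim X=n$, $\operatorname{vol}(K_X)\leq v$, and $X$ has birational good reduction outside $S$.
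\end{thm}

\begin{proof}
By the theorem of Hacon--McKernan, Takayama, and Tsuji (cf.\ \cite{HM}), there is $m$, depending only on $n$, such that $|mK_X|$ defines a birational map. The image is a nondegenerate geometrically integral subvariety of a projective space over $F$, of degree at most $m^nv$. The dimension of this projective space is therefore less than $m^nv+n$.

Consequently, the images are fibers over $F$-points of a single projective family of geometrically integral varieties. The base $T$ of this family is a finite union of subschemes of finite type of Hilbert schemes. Stratifying $T$ and resolving singularities over each stratum, we obtain a smooth projective family in which every $X$ is $F$-birational to the fiber over some $F$-point.

We keep only the connected strata in which some $X$ occurs. By the invariance of plurigenera, all the remaining geometric fibers are of general type, so they have good minimal models by \cite{BCHM}. By Theorem \ref{family}, the varieties $X$ form finitely many birational classes over $\overline F$. We conclude by Lemma \ref{twist}.
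\end{proof}

\begin{cor}
Assume (V), and fix $F,S,n,v$. Up to isomorphism, there are only finitely many smooth projective geometrically connected $F$-varieties $X$ of dimension $n$, with $K_X$ ample and $K_X^n\leq v$, which have a smooth proper model at every place outside $S$.
\end{cor}

\begin{proof}
Such a variety is the Proj of its canonical ring, which is a birational invariant. Hence the corollary follows from Theorem \ref{main}.
\end{proof}

\begin{rem}
The hypothesis (V) enters only through Lemma \ref{trunc}. Our argument gives no effective bound. It is written for number fields, whereas \cite{NT} also treats finitely generated fields of characteristic $0$.
\end{rem}

\end{document}
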